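# Hölder continuity of optimal maps up to the boundary under the weak Ma–Trudinger–Wang condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** For costs satisfying the weak Ma–Trudinger–Wang condition and densities bounded above and below, we prove that the optimal map between arbitrary mutually $c$-convex domains is a bi-Hölder homeomorphism of their closures. Neither smoothness nor strong convexity of the domains is assumed. The exponent depends only on the dimension and on the local oscillation ratio $\rho$ of the densities. It is at least of order $\rho^{-1/2}$, which is sharp for $n\ge3$, and it tends to $1$ as $\rho\to1$.

## 1. Introduction

Let $n\ge2$, and let $X,Y\subset\mathbb R^n$ be closures of nonempty bounded open sets. Let the cost $c$ be $C^4$ near $X\times Y$. Put $b=-c$ and $B=(b_{x^iy^j})$. We assume the following at every $(x,y)\in X\times Y$.

* **(H1)** $B$ is invertible, $b_y(\cdot,y)$ is injective on $X$, and $b_x(x,\cdot)$ is injective on $Y$.
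* **(H2)** The sets $b_y(X,y)$ and $b_x(x,Y)$ are convex.
* **(H3)** Condition A3w holds: whenever $\xi\cdot B\eta=0$,
$$\mathfrak S(\xi,\eta):=(b_{ij,kl}-b_{ij,r}b^{r,s}b_{s,kl})\xi^i\xi^j\eta^k\eta^l\ge0 .$$

Here a comma separates $x$-derivatives from $y$-derivatives, and $(b^{r,s})=B^{-1}$.

Let $\mu=f\,dx$ and $\nu=g\,dy$ be probability measures on $X$ and $Y$, and let $T$ be the optimal map. Let $\Omega\subset X$ be *relatively* open, so that it may contain boundary points. We assume, for positive constants $\lambda,\Lambda$:

* **(H4)** $f\le\Lambda$ on $X$, $f\ge\lambda$ on $\Omega$, and $\lambda\le g\le\Lambda$ on $Y$.

Define
$$\rho(r)=\operatorname{ess\,sup}\Big\{\frac{f(x)g(y)}{f(x')g(y')}:\ x,x'\in\Omega,\ y,y'\in Y,\ |x-x'|\le r,\ |y-y'|\le r\Big\}\le(\Lambda/\lambda)^2 .$$

### Previous results

*Interior regularity.* Figalli, Kim and McCann [FKM, Theorem 2.1] proved that $T$ is injective and locally Hölder continuous in $\Omega\cap\operatorname{int}X$, provided the sets in (H2) are strongly convex; see also Vétois [Ve]. Guillen and Kitagawa [GK] removed strong convexity when the cost is well behaved on larger domains. Chen and Wang [CW] removed it when either the source support is compactly contained in such a domain or $n\le4$. For the quadratic cost, Forzani and Maldonado [FM] gave explicit interior exponents. The usual argument through Alexandrov's maximum principle gives the order $\rho^{-1}$.

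*Boundary regularity for the quadratic cost.* Caffarelli [C] proved global Hölder continuity on convex domains. Every exponent below $1$ was obtained by Savin and Yu [SY] in the plane for constant densities, by Chen, Liu and Wang [CLW] on $C^{1,1}$ convex domains for continuous densities, and by Collins and Tong [CT] on arbitrary convex domains for Dini densities.

*Boundary regularity for general costs.* Under the strict condition of [MTW], Loeper [Lo] and Liu [Li] obtained dimensional Hölder exponents. Under that condition, Hong and Wang [HW] proved $T\in C^{1,\gamma}(X)$ for $C^{1,\beta}$ domains and Hölder densities. Under A3w, Trudinger and Wang [TW] proved global smoothness for smooth data on uniformly $c$-convex domains. The recent global Sobolev and Hölder estimates of Li, Wang and Wang, as described in [JLLS], also assume uniform $c$-convexity. On closed weak-MTW manifolds, bi-Hölder estimates with a non-explicit exponent are proved in [O].

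### New results

**Theorem 1.** *Assume (H1)–(H4). Then $T$ has a representative that maps $\Omega$ homeomorphically onto a relatively open subset of $Y$. Suppose $\rho(r_0)\le\rho$ for some $r_0>0$ and $\rho>1$, and put*
$$\alpha=\max\Big\{\frac1{C_n\sqrt\rho},\ 1-C_n\sqrt{\rho-1}\Big\},$$
*where $C_n\ge 1$ is a suitable dimensional constant. For every compact $E\subset\Omega$,*
$$C^{-1}|x-x'|^{1/\alpha}\le|T(x)-T(x')|\le C|x-x'|^\alpha\qquad(x,x'\in E).\tag{1.1}$$
*The constant $C$ depends only on $c,X,Y,\lambda,\Lambda,\rho,r_0$ and $\operatorname{dist}(E,X\setminus\Omega)$. In particular, if $\Omega=X$, then $T:X\to Y$ is a bi-Hölder homeomorphism.*

**Theorem 2.** *Assume (H1)–(H4). If $f$ is continuous on $\Omega$ and $g$ is continuous on $Y$, then (1.1) holds for every $\alpha\in(0,1)$. If $\int_0^1(\rho(r)-1)\,dr/r<\infty$, then for every compact $E\subset\Omega$,*
$$\Big|\log\frac{|T(x)-T(x')|}{|x-x'|}\Big|\le C\sqrt{\log\frac1{|x-x'|}}\qquad\big(x,x'\in E,\ 0<|x-x'|\le\tfrac12\big).$$

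**Theorem 3.** *Let $n\ge3$ and let $\rho$ be large. There are data satisfying (H1)–(H4), with $c=-x\cdot y$ and $\rho(r)\le\rho$ for all $r$, such that $T\notin C^\alpha_{\rm loc}(\Omega)$ for every $\alpha>6\rho^{-1/2}$.*

Theorem 1 contains the main theorem of [FKM]. It removes strong convexity with no replacement hypothesis, holds up to the boundary, and has an exponent of sharp order for $n\ge3$. Theorems 1 and 2 extend the Hölder estimates of [C] and [CT] for nondegenerate densities from the quadratic cost to all A3w costs. Condition A3w is necessary even for continuity [Lo]. We make no novelty claim for the first assertion of Theorem 2 in the quadratic case.

There are two main new ingredients. The first is a comparison of thin shells in the source and the target (Section 3). It replaces Alexandrov estimates and applies equally to sections that meet the boundary. The second is a monotonicity formula inspired by Yuan [Y] and Collins–Tong [CT]. Hong and Wang [HW] adapted that method to strictly regular costs using the cross-difference of the cost. We use instead the squared geodesic distance of the Kim–McCann metric [KM], for which A3w gives a Hessian comparison with a small error (Section 5).

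## 2. Preliminaries

Constants $C$, and thresholds implicit in the word "small", have the dependence stated in Theorem 1. Constants $C_n$ depend only on $n$. Both may change from line to line.

By Kantorovich duality [Vi], there are Lipschitz functions
$$u(x)=\max_{y\in Y}\big(b(x,y)-v(y)\big),\qquad v(y)=\max_{x\in X}\big(b(x,y)-u(x)\big)$$
such that the optimal plan is concentrated on $\Sigma=\{G=0\}$, where
$$G(x,y)=u(x)+v(y)-b(x,y)\ge0 .$$
The compact set $\Sigma$ projects onto both $X$ and $Y$. For a.e. $x$ we have $\Sigma(x)=\{T(x)\}$ and $Du(x)=b_x(x,T(x))$. For compact $K\subset X$ and $L\subset Y$,
$$\mu(K)\le\nu(\Sigma(K)),\qquad \nu(L)\le\mu(\Sigma^{-1}(L)).\tag{2.1}$$

We call $b_y(\cdot,y)$ the *$y$-coordinates* on $X$. A *$y$-segment* is an affinely parametrized segment in these coordinates. The $x$-coordinates and $x$-segments in $Y$ are defined symmetrically. By (H1) and compactness, all these coordinate maps are uniformly bi-Lipschitz. For a convex set $K$ in given coordinates, write
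$$K[a,t]=a+t(K-a).$$

The next lemma is a form of the quantitative quasiconvexity of [GK].

**Lemma 4.** *There is $C_0=C_0(c,X,Y)$ with the following property. Let $(x_t)_{0\le t\le1}$ be a $y_0$-segment, let $y\in Y$, and put $F(t)=b(x_t,y)-b(x_t,y_0)+\mathrm{const}$. If $M\ge\exp(C_0|x_1-x_0||y-y_0|)$, then*
$$F'(s)_+\le MF'(t)_+\qquad(s\le t),\tag{2.2}$$
$$F(t)-F(0)\le\frac{Mt}{1-t}\big(F(1)-F(t)\big)_+\qquad(t<1).\tag{2.3}$$
*If $F(0)\le a_0\le a_1$ and $F(1)\le a_1$, then*
$$F(t)\le a_0+\min\Big\{Mt,\ 1-\frac{1-t}M\Big\}(a_1-a_0).\tag{2.4}$$
*The same statements hold with $X$ and $Y$ interchanged.*

*Proof.* Decomposing $\xi$ parallel and orthogonal to $B\eta$, we get from (H3) that
$$\mathfrak S(\xi,\eta)\ge-C|\xi||\eta||\xi\cdot B\eta| .$$
Fix $t_0$, and let $y_s$ be the $x_{t_0}$-segment from $y_0$ to $y$. The function
$$s\mapsto\partial_t^2|_{t=t_0}\big[b(x_t,y_s)-b(x_t,y_0)\big]$$
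and its first derivative vanish at $s=0$. Its second derivative is $\mathfrak S(\dot x_{t_0},\dot y_s)$. Moreover $\dot x_{t_0}\cdot B\dot y_s=F'(t_0)$ for all $s$. Hence $F''\ge-C_0|x_1-x_0||y-y_0||F'|$, which gives (2.2).

The mean value theorem on $[0,t]$ then gives (2.3). Rearranging (2.3), we obtain
$$F(t)\le(1-\vartheta)F(0)+\vartheta\max\{F(0),F(1)\},\qquad\vartheta=\frac{Mt}{Mt+1-t}.$$
Since $1\le Mt+1-t\le M$, (2.4) follows. ∎

For $h>0$ define the sections
$$S(y,h)=\{x\in X:G(x,y)\le h\},\qquad S^*(x,h)=\{y\in Y:G(x,y)\le h\}.$$
Along a $y_0$-segment, $G(\cdot,y_0)$ is a maximum of functions $F$ as above. By (2.4), its sublevel sets are convex in $y_0$-coordinates, as observed in [FKM, Li]. Also,
$$G(x_t,y_0)\le Mt\,G(x_1,y_0)\qquad\text{if }(x_0,y_0)\in\Sigma,\tag{2.5}$$
with $M=\exp(C_0|x_1-x_0|\operatorname{diam}Y)$. Since $G$ is Lipschitz, sections of small height $h$ contain balls of radius $h/C$.

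## 3. Comparison of thin shells

Fix $y_0\in Y$, $h>0$ and $x_1\in S(y_0,h/2)$. Put $K=S(y_0,h)$, and fix $M\ge\exp(C_0\operatorname{diam}K\operatorname{diam}Y)$.

In this section, affine operations and volumes refer to $y_0$-coordinates on $X$ and $x_1$-coordinates on $Y$. Let $\tilde f,\tilde g$ be the densities of $\mu,\nu$ in these coordinates. Their suprema and infima are essential ones.

Call $x\in K$ *$\theta$-deep* if $x+\theta(K-K)\subset K$. By John's lemma, $\bar x+\mathcal E\subset K\subset\bar x+n\mathcal E$ for some point $\bar x$ and centered ellipsoid $\mathcal E$. Hence
$$\text{every point of }K[\bar x,1-s]\text{ is }\tfrac s{2n}\text{-deep}\qquad(0<s<1).\tag{3.1}$$

Put $\varphi_y(x)=b(x,y)-b(x,y_0)-b(x_1,y)+b(x_1,y_0)$. Then $\varphi_y(x_1)=0$, $\varphi_{y_0}\equiv0$, and
$$\varphi_y(x')-\varphi_y(x)=G(x',y_0)-G(x',y)-G(x,y_0)+G(x,y).\tag{3.2}$$

**Proposition 5.** *Let $0<\theta\le1$. Let $K'\subset K$ be a compact set of positive volume consisting of $\theta$-deep points. Put*
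$$A=1+M/\theta,\qquad\tau=1/(4MA),\qquad L=\{y\in Y:\varphi_y\le Ah\text{ on }K\}.$$

*(i) The set $L$ is convex and contains $S^*(x_1,h)$, hence also $y_0$. Moreover $\Sigma^{-1}(L[y_0,\tau])\subset K$.*

*(ii) Define $R$ by $-Rh=\min\{\varphi_y(x):x\in K,\ y\in L\}$. Then*
$$R^2\le C(n,M,\theta)\,\frac{|K|}{|K'|}\,\frac{\sup_K\tilde f}{\inf_{K'}\tilde f}\,\frac{\sup_L\tilde g}{\inf_L\tilde g}.$$

*(iii) $G(x,y)\le(R+2)h$ for all $x\in K$ and $y\in S^*(x_1,h)$.*

*Proof.* (i) For $x\in K$, Lemma 4 applies to $y\mapsto\varphi_y(x)$ along $x_1$-segments. Thus $L$ is convex, and $\varphi_y\le M\tau Ah=h/4$ on $K$ whenever $y\in L[y_0,\tau]$. The inclusion $S^*(x_1,h)\subset L$ follows from (3.2), since $A\ge2$.

Suppose $y\in L[y_0,\tau]$ and $(x,y)\in\Sigma$ with $x\notin K$. On the $y$-segment from $x_1$ to $x$ we have $G(\cdot,y)\le G(x_1,y)$. This segment contains a point $x'$ with $G(x',y_0)=h$. Then $x'\in K$, and (3.2) gives $\varphi_y(x')\ge h/2$, a contradiction.

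(ii) We first claim that
$$(x,y)\in\Sigma,\quad x\ \text{is }\theta'\text{-deep}\quad\Longrightarrow\quad|\varphi_y|\le(1+M/\theta')h\ \text{ on }K.\tag{3.3}$$
Indeed, (3.2) gives $\varphi_y(x')-\varphi_y(x)\le h$ for all $x'\in K$. Applying (2.3) on the segment from $x'$ to $x+\theta'(x-x')\in K$ gives $\varphi_y(x)-\varphi_y(x')\le Mh/\theta'$. These inequalities bound the oscillation of $\varphi_y$ on $K$. Since $\varphi_y(x_1)=0$, the claim follows.

Put $R'=\tau R/(4M^2)$. We may assume $R'\ge8nM$, since otherwise (ii) holds trivially. In particular $R\ge4MA$. Let the minimum defining $R$ be attained at $(x_*,y_*)$, and put $\psi(y)=\varphi_y(x_*)$. By (2.4),
$$\psi\le Ah-\frac{1-t}MRh\qquad\text{on }L[y_*,t].\tag{3.4}$$

*A thin shell in $L$.* By (3.3), $\Sigma(K')\subset L\cap\{\psi\ge-Ah\}$. By (3.4), this set is disjoint from $L[y_*,1-3MA/R]$. Hence (2.1) gives
$$|K'|\inf_{K'}\tilde f\le\frac{3nMA}R|L|\sup_L\tilde g.\tag{3.5}$$

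*A thin shell in $K$.* On $L_1=L[y_*,1/2]$, (3.4) gives $\psi\le-Rh/(4M)$. Put
$$L_2=y_0+\tau(L_1-y_0)\subset L[y_0,\tau].$$
Apply (2.4), with $t=1-\tau$, to the segments from points of $L_1$ to $y_0$. Since $\psi(y_0)=0$, we get $\psi\le-R'h$ on $L_2$.

By (i), $\Sigma^{-1}(L_2)\subset K$. By (3.3), none of its points is $(2M/R')$-deep. By (3.1), it is therefore disjoint from $K[\bar x,1-4nM/R']$. Hence (2.1) gives
$$(\tau/2)^n|L|\inf_L\tilde g\le\frac{4n^2M}{R'}|K|\sup_K\tilde f.\tag{3.6}$$
Multiplying (3.5) by (3.6) and cancelling $|L|>0$ proves (ii).

(iii) By (3.2), $G(x,y)\le G(x,y_0)+G(x_1,y)-\varphi_y(x)\le(R+2)h$. ∎

## 4. The exponent $1/(C_n\sqrt\rho)$

For a base point $z_0=(x_0,y_0)$, define the cross-difference
$$\delta(x,y)=b(x,y)-b(x,y_0)-b(x_0,y)+b(x_0,y_0).$$
In this section $z_0\in\Sigma$ and $x_0\in E$. Then $\delta(x,y)=G(x,y_0)+G(x_0,y)-G(x,y)$. In particular,
$$G(x,y_0)+G(x_0,y)=\delta(x,y)\le C|x-x_0||y-y_0|\qquad\text{on }\Sigma.\tag{4.1}$$
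Since $E$ is arbitrary, each estimate can also be used on a slightly larger compact subset of $\Omega$.

### A four-point inequality

We claim that
$$G(x,y)\le C\big[G(x,y_0)+G(x_1,y_0)+G(x_1,y)\big]\qquad(x,x_1\in X,\ y\in Y).\tag{4.2}$$
Take any $h$ greater than twice the bracket, and use the notation of Section 3. Choose $s\in[1/C,1]$ with $X[x_0,s]\subset\Omega$. The set
$$K'=x_0+s\big(K[\bar x,1/2]-x_0\big)$$
lies in $\Omega$, has volume $(s/2)^n|K|$, and consists of $s/(4n)$-deep points. Proposition 5 gives $G(x,y)\le Ch$, which proves (4.2).

Taking $x_1=x_0$ in (4.2) gives
$$|\delta(x,y)|\le C\big[G(x,y_0)+G(x_0,y)\big]\qquad\text{on }X\times Y.\tag{4.3}$$
Taking instead $x=x_0$ and $y=y_1$ gives the engulfing inequality
$$G(x_0,y_1)\le N\,G(x_1,y_0)\qquad\text{for }(x_1,y_1)\in\Sigma,\tag{4.4}$$
for now with $N=C$.

### From engulfing to growth

The differential inequality below follows the idea of [FM].

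**Lemma 6.** *Suppose (4.3) holds, and (4.4) holds with some $N\ge1$ whenever $|y_1-y_0|\le r$. Then*
$$|x-x_0|^{N+1}\le CG(x,y_0)\qquad(x\in X),$$
*where $C$ also depends on $N$ and $r$. The symmetric statement holds as well.*

*Proof.* Let $y_t$ be the $x_0$-segment from $y_0$ to any point of $Y$. The function $\psi(t)=G(x_0,y_t)$ is Lipschitz and nondecreasing. Let $0<t<t_0:=\min\{1,r/C\}$ be a point of differentiability with $\psi(t)>0$. Choose $x'\in\Sigma^{-1}(y_t)$, and put $F(s)=\delta(x',y_s)$.

The function $\psi(s)-F(s)=G(x',y_s)-G(x',y_0)$ is minimal at $s=t$, so $\psi'(t)=F'(t)$. By (4.4), $F(t)\ge(1+1/N)\psi(t)$. Since $F(0)=0$, applying (2.2) on $[0,t]$ gives
$$t\psi'(t)\ge e^{-Ct}(1+1/N)\psi(t).$$
Integrating up to $t_0$ yields $\psi(t)\le Ct^{1+1/N}$ for $t\le t_0$.

Thus $G(x_0,\cdot)\le Ct^{1+1/N}$ on $Y[y_0,t]$, a set containing a ball of radius $t/C$. For $x\in X$ we have $|\delta_y(x,\cdot)|\ge|x-x_0|/C$. Following the gradient flow from the center shows that $\delta(x,\cdot)$ oscillates by at least $t|x-x_0|/C$ on this ball. By (4.3),
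$$t|x-x_0|\le C\big(G(x,y_0)+t^{1+1/N}\big).$$
Take $t=(\epsilon|x-x_0|)^N$ with $\epsilon$ small. ∎

We apply Lemma 6 in both directions. The hypothesis of the symmetric version is (4.4) with base point $(x_1,y_1)$, where $x_1$ is near $x_0$. We obtain $\beta\in[1/C,1]$ such that
$$|x-x_0|\le CG(x,y_0)^\beta,\qquad|y-y_0|\le CG(x_0,y)^\beta\qquad(x\in X,\ y\in Y).\tag{4.5}$$
Together with (4.1), this gives
$$|z-z_0|\le C\min\{|x-x_0|,|y-y_0|\}^\beta\qquad\text{for }z=(x,y)\in\Sigma.\tag{4.6}$$
So over $\Omega$, the set $\Sigma$ is the graph of a continuous injective map $T$ with continuous inverse. Every $y\in Y$ near $y_0$ is paired in $\Sigma$ with some $x$, and $x\in\Omega$ by (4.6). Hence $T(\Omega)$ is relatively open. If $\Omega=X$, then $T(\Omega)=Y$ because $\Sigma$ projects onto $Y$.

### The improved engulfing constant

Let $h$ be small. By (4.5), $K=S(y_0,h)$ has small diameter and lies in $\Omega$. Apply Proposition 5 with
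$$M=2,\qquad K'=K[\bar x,1/2],\qquad\theta=1/(4n).$$
Part (i) gives $L[y_0,\tau]\subset\Sigma(K)$, so $L$ also has small diameter by (4.6).

Thus both diameters are below $r_0$, and the Jacobians of the coordinate changes are nearly constant on $K$ and $L$. The product of the two density ratios in part (ii) is therefore at most $2\rho$, and $R\le C_n\sqrt\rho$.

By part (iii), (4.4) holds with $N=C_n\sqrt\rho$ for all $(x_1,y_1)\in\Sigma$ near $z_0$. Lemma 6, in both directions, and (4.1) now give
$$|x-x_0|^{N+1}+|y-y_0|^{N+1}\le C|x-x_0||y-y_0|\qquad\text{on }\Sigma .$$
This proves (1.1) with exponent $1/N$.

## 5. The squared Kim–McCann distance

The Kim–McCann metric is the $C^2$ pseudo-Riemannian metric
$$\langle(\xi,\eta),(\xi',\eta')\rangle=\xi\cdot B\eta'+\xi'\cdot B\eta,$$
defined near $X\times Y$. We use the following computations from [KM, Section 4]. The only nonzero Christoffel symbols are $\Gamma=B^{-T}b_{yxx}$ and $\Gamma^*=B^{-1}b_{xyy}$. Thus parallel transport preserves the two factors, and geodesics satisfy
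$$\ddot x+\Gamma(\dot x,\dot x)=0,\qquad\ddot y+\Gamma^*(\dot y,\dot y)=0.\tag{5.1}$$
In the Jacobi equation $Z''+\mathcal RZ=0$ along a geodesic,
$$\langle\mathcal R(0,k),(0,k)\rangle=\mathfrak S(\dot x,k).\tag{5.2}$$

Fix $z_0\in X\times Y$. For $z=(x,y)$ near $z_0$, let $z(t)$, $0\le t\le1$, be the short geodesic from $z_0$ to $z$. Put
$$V(z)=(\xi,\eta)=\dot z(1),\qquad\sigma(z)=\xi\cdot B\eta .$$
The field $V$ is $C^1$. Equation (5.1) and its linearization give
$$|\xi-(x-x_0)|\le C|x-x_0|^2,\qquad|DV-\mathrm{Id}|\le C|z-z_0|,\tag{5.3}$$
and the analogous bound for $\eta$. By the first variation formula, $V$ is the gradient of $\sigma$:
$$\sigma_x=B\eta,\qquad\sigma_y=B^T\xi .\tag{5.4}$$
Also $V(z(t))=t\dot z(t)$ and $\sigma(z(t))=t^2\sigma(z)$.

**Lemma 7.** *If $z\in X\times Y$ and $|z-z_0|$ is small, the following hold.*

*(a) The geodesic $z(t)$ lies in $X\times Y$.*

*(b) The matrix $Q=-\xi_yB^{-1}$ is symmetric, and for all $p\in\mathbb R^n$,*
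$$Qp\cdot p\ge-C|\xi|^2\sigma_+|p|^2-C|\xi||p||\xi\cdot p| .$$

*(c) If $x_t$ is the $y_0$-segment from $x_0$ to $x$, then*
$$\delta(z)\le2\sigma(z)_+,\qquad\sigma(z)\le2\big(\partial_t|_{t=1}\delta(x_t,y)\big)_+ .$$

*The symmetric statements also hold.*

*Proof.* (a) The set $X$ is a diffeomorphic image of a convex body, so it satisfies a uniform interior cone condition. That is, there are $\kappa_0\ge1/C$ and a unit vector $e$ such that $\bar B(x'+se,\kappa_0s)\subset X$ for all $x'\in X$ near $x_0$ and all small $s>0$. Choose $e^*$ similarly for $Y$, and set
$$z^m(t)=z(t)+m(1+t-t^2)(e,e^*).$$
This curve lies in $X\times Y$ for $m=C|z-z_0|$. Let $m\ge0$ be the least value for which it does, and suppose $m>0$.

The endpoints of $z^m$ are interior points, so the curve touches the boundary at some $t\in(0,1)$. By symmetry we may assume $x^m(t)\in\partial X$. By (H2), some function $k\cdot b_y(\cdot,y^m(t))$ with $k\ne0$ attains its maximum over $X$ at $x^m(t)$. Normalize its gradient $\mathbf n=Bk$ at that point to have length one. The cone condition gives $\mathbf n\cdot e\le-\kappa_0$. The second derivative test along $x^m$ and (5.1) give
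$$0\ge\mathbf n\cdot\big(\ddot x^m+\Gamma_{z^m}(\dot x^m,\dot x^m)\big)\ge2\kappa_0m-C|z-z_0|m>0 .$$
This contradiction shows that $m=0$.

(b) The covariant derivative $H=\nabla V$ is self-adjoint. Jacobi fields vanishing at $t=0$ satisfy $tZ'=HZ$. Hence, along the geodesic,
$$tH'=H-H^2-t^2\mathcal R,\qquad H\dot z=\dot z .$$
Use parallel frames in which a vector $(\xi',\eta')$ at $t=1$ has components $(\xi',B\eta')$. Then $\dot z$ has constant components $(a,\bar a)$, with $a=\xi(z)$ and $a\cdot\bar a=\sigma(z)$. By self-adjointness,
$$H=\begin{pmatrix}A&-Q\\ *&A^T\end{pmatrix}$$
with $Q(t)$ symmetric. The matrix $Q(1)$ is the one in the statement. By (5.3), $A$ is close to the identity and $Q(0)=0$.

Let $\mathcal S$ be the upper right block of $\mathcal R$. Then
$$tQ'=Q-AQ-QA^T+t^2\mathcal S,\qquad Aa=a+Q\bar a .\tag{5.5}$$
By (5.2), (H3) and (a), we have $|\mathcal S|\le C|a|^2$ and $\mathcal S\ge0$ on $a^\perp$. Taking the Frobenius product of the first equation with $Q$ gives $|Q|'\le Ct|a|^2$ a.e. Hence $|Q|\le Ct^2|a|^2$. In particular, we may assume $a\ne0$.

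Let $m(t)$ be the minimum of $Q(t)k\cdot k$ over unit vectors $k\perp a$. At a minimizer,
$$Qk=mk+\vartheta a,\qquad|\vartheta|\le Ct^2|a| .$$
The second equation in (5.5) gives $Aa\cdot k=m\,\bar a\cdot k+\vartheta\sigma(z)$. Therefore, for a.e. $t$,
$$tm'=tQ'k\cdot k\ge m\big(1-2Ak\cdot k-2\vartheta\,\bar a\cdot k\big)-2\vartheta^2\sigma(z).$$
The factor multiplying $m$ is negative. So $m'\ge-C|a|^2\sigma(z)_+$ a.e. where $m<0$, and $m(1)\ge-C|a|^2\sigma(z)_+$. Decomposing $p$ parallel and orthogonal to $a$, and using $|Q(1)|\le C|a|^2$, proves (b).

(c) Let $y_s$ be the $x$-segment from $y_0$ to $y$, so that $B\dot y_s=p:=\delta_x(z)$. Put $F(s)=\sigma(x,y_s)$. Then $F(0)=0$, and $F'=\xi\cdot p$ by (5.4). By (b), for $z$ close to $z_0$,
$$F''=-Qp\cdot p\le\tfrac14(|F'|+F_+).$$

Let $d=\max F'_+$. Then $F\le d$ and $(F'_+)'\le d/2$ a.e. Hence $F(1)\le d\le2F'(0)_+$. The geodesic from $z_0$ to $(x,y_0)$ is $(x_t,y_0)$, so $F'(0)=\dot x_1\cdot p$. This proves the second inequality.

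Next we show that $F'(1)\le2F(1)_+$. Suppose instead that $d_1:=F'(1)>2F(1)_+$. On the maximal interval $(s_0,1]$ where $F'>0$, we have $F\le d_1/2$. There, $F''\le3d_1/8$ whenever $F'\le d_1$. Thus $F'\ge d_1/2$ throughout the interval. This forces $s_0=0$ and $F(1)\ge d_1/2$, a contradiction.

We have proved $\xi\cdot\delta_x\le2\sigma_+$. By symmetry, $\eta\cdot\delta_y\le2\sigma_+$. By (a), these inequalities apply along the geodesic and give $\frac d{dt}\delta(z(t))\le4t\sigma(z)_+$. Integration proves the first inequality. ∎

## 6. Monotonicity and exponents near one

Assume $\rho(r_0)\le2$. Fix $z_0\in\Sigma$ with $x_0\in E$, and let $0<h\le h_0$ with $h_0$ small. Write $S_h=S(y_0,h)$ and $S_h^*=S^*(x_0,h)$. Near $z_0$, the set $\Sigma$ is a graph over either factor, and both densities are bounded above and below. Since (4.3) and (4.5) are symmetric, all arguments in this section are symmetric in $X$ and $Y$.

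We restrict $\sigma,\xi,\eta$ to $\Sigma$ near $z_0$, and regard them as functions of either $x$ or $y$. By (4.1), (4.5) and Lemma 7(c), $\sigma>0$ away from $z_0$, and
$$G(x,y_0)+G(x_0,y)\le2\sigma .$$
Put
$$\phi=(1-\sigma/h)_+^2,\qquad\chi=2(1-\sigma/h)_+ .$$
These functions vanish unless $x\in S_{2h}$ and $y\in S_{2h}^*$, and we extend them by zero. They satisfy $\phi\le\chi\le2$ and $h\partial_h\phi=\chi\sigma/h$.

Let $q(x)=b_y(x,y_0)-b_y(x_0,y_0)$, and define
$$I(h)=\int_X\phi\,dx,\qquad J(h)=\int_X|q|^2\phi\,dx,\qquad a(h)=\max_{S_{2h}}|q| .$$

**Lemma 8.** *We have*
$$I\le|S_{2h}|\le C_nI,\qquad a^2I\le C_nJ,\qquad|S_{2h}^*|\le CI,\qquad I\le Ch^{n/2}.$$

*Proof.* By (4.5), we may use Lemma 4 with $M=2$, and the Jacobian of $q$ varies by a factor at most $2$ on $S_{2h}$.

Let $x\in K_0:=S_{2h}[x_0,1/64]$, in $y_0$-coordinates, and let $y=T(x)$. The $y_0$-segment $x_t$ from $x_0$ to $x$ extends to $t=2$. By (2.5),
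$$\delta(x_2,y)-\delta(x,y)\le G(x_2,y_0)\le h/8 .$$
By (2.2), $\partial_t|_{t=1}\delta(x_t,y)\le h/4$. Lemma 7(c) gives $\sigma\le h/2$. Thus $\phi\ge1/4$ on $K_0$, which proves the first assertion.

If $x_*$ maximizes $|q|$ on $K_0$, then $|q|\ge a/128$ on $K_0[x_*,1/4]$. This proves the second assertion. The third follows by symmetry, since $\int_Y\phi\,dy$ is comparable to $I$.

For the last assertion, let $\bar y+\mathcal E$ be the John ellipsoid of $S_{2h}^*$ in $x_0$-coordinates. For $x\in S_{2h}$, (4.3) gives $|\delta(x,\cdot)|\le Ch$ on it. Applying (2.2) along its radii shows that
$$W(x):=B(x_0,\bar y)^{-T}\delta_y(x,\bar y)\in Ch\,\mathcal E^\circ,$$
where $\mathcal E^\circ$ is the polar ellipsoid. The map $W$ is uniformly bi-Lipschitz. Hence $|S_{2h}|\le Ch^n/|\mathcal E|$, and so $I^2\le C|S_{2h}||S_{2h}^*|\le Ch^n$. ∎

### Integration by parts

The formula defining $u$ extends it semiconvexly to a ball around $x_0$. Since $Du=b_x(x,T)$, the continuous map $T$ has bounded variation in $\operatorname{int}X$ near $x_0$. We use the chain rule for continuous BV maps [AFP, Theorem 3.96]. On $\operatorname{int}X$ near $x_0$, consider the symmetric matrix-valued measure
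$$w:=B\,DT=D^2u-b_{xx}(x,T)\,dx .$$
Its singular part is nonnegative by semiconvexity. Its density $w^{ac}$ is nonnegative because $G(\cdot,T(x))$ is minimal at $x$.

Apply the Gauss–Green formula to $Du$ on $S_{2h}$. In $y_0$-coordinates this is a convex body containing a ball of radius $h/C$, so its perimeter is at most $C|S_{2h}|/h$. Therefore
$$h\int\phi\,d(\operatorname{tr}w)\le CI.\tag{6.1}$$

Where $\phi>0$, we have $\sigma\le h$ and $|z-z_0|\le Ch^\beta$. There Lemma 7(b) and Young's inequality give
$$Q\ge-\kappa\big(h\,\mathrm{Id}+\xi\otimes\xi/h\big),\qquad\kappa:=Ch^\beta\le\tfrac12 .$$
The domain $X$ is Lipschitz. By Lemma 7(a), geodesics reach $\partial X$ from within $X$, so the outer normal $\mathbf n$ satisfies $\xi\cdot\mathbf n\ge0$ wherever it exists.

Define a measure on $X$ by
$$\omega=\phi\,(\xi\cdot\mathbf n)\,\mathcal H^{n-1}|_{\partial X}+\Big(\phi Q+\kappa h\phi\,\mathrm{Id}+\frac\chi h\xi\otimes\xi\Big):w,$$
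and put $P=w^{ac}\xi\cdot\xi$. The preceding inequalities show that
$$\omega':=\omega-(1-\kappa)\frac\chi hP\,dx\ge0.\tag{6.2}$$

By (5.4) and the chain rule,
$$\operatorname{div}(\phi\xi)=\Big(\phi\operatorname{tr}\xi_x-\frac{\chi\sigma}h\Big)dx-\Big(\phi Q+\frac\chi h\xi\otimes\xi\Big):w,$$
where $\xi_x$ is the partial derivative at fixed $y$. Apply Gauss–Green on $X$ to $\phi\xi$ and to $|q|^2\phi\xi$. By (5.3),
$$\operatorname{tr}\xi_x=n+O(h^\beta),\qquad\xi\cdot D|q|^2=(2+O(h^\beta))|q|^2 .$$
Using (6.1) and Lemma 8 for the term containing $\kappa$, we obtain
$$\omega(X)=nI-hI'+O(h^\beta)I,\tag{6.3}$$
$$\int|q|^2d\omega=(n+2)J-hJ'+O(h^\beta)J.\tag{6.4}$$

### The monotonicity formula

Let $w^*=B^TD(T^{-1})$ and $P^*=w^{*,ac}\eta\cdot\eta$ be the corresponding objects on $Y$. By Alexandrov's theorem, $T$ and $T^{-1}$ are differentiable a.e. near the base point. Both preserve null sets there. Hence, a.e., $w^{ac}$ is invertible and $w^{*,ac}=B^T(w^{ac})^{-1}B$. The Cauchy–Schwarz inequality gives $PP^*\ge\sigma^2$, so
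$$P+P^*\ge2\sigma+\frac{(P-\sigma)^2}P\qquad\text{a.e.}\tag{6.5}$$

Under $y=T(x)$ we have $dy=(f/g\circ T)\,dx$. Put $k=\sup_{S_{2h}^*}g/\inf_{S_{2h}}f$ and $\varepsilon(h)=\rho(Ch^\beta)-1\le1$. Then, on $\{\phi>0\}$,
$$dx\le k\,dy\le(1+\varepsilon)\,dx .$$
The versions of (6.2) and (6.3) on $Y$ therefore give
$$(1-\kappa)\int\frac\chi hP^*dx\le k\int_Y\Big(n\phi-\frac{\chi\sigma}h\Big)dy+Ch^\beta I\le n(1+\varepsilon)I-hI'+Ch^\beta I .$$
Add (6.3), and use (6.5) and $0\le hI'=\int\chi\sigma/h\,dx\le C_nI$. For a suitable $C_1\le C$, this gives
$$\omega'(X)+\frac12\int\frac\chi h\frac{(P-\sigma)^2}P\,dx\le\Delta I,\qquad\Delta(h):=2n-\frac{4hI'}I+n\varepsilon+C_1h^\beta .\tag{6.6}$$
In particular, $0\le\Delta\le C_n$.

Put
$$\ell=\log(h_0/h),\qquad\Theta=\int_h^{h_0}\varepsilon(s)\frac{ds}s\le\ell .$$
Integrate the definition of $\Delta$, using $I(h)\le Ch^{n/2}$ and $I(h_0)\ge1/C$. We get
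$$\int_h^{h_0}\Delta(s)\frac{ds}s\le n\Theta+C.\tag{6.7}$$

### Decay of sections

By (6.2) and (6.3), $\int(\chi/h)P\,dx\le C_nI$. Thus (6.6), Cauchy–Schwarz and Lemma 8 give
$$\int|q|^2d\omega\le hJ'+a^2\Big(\omega'(X)+\int\frac\chi h|P-\sigma|\,dx\Big)\le hJ'+C_n\sqrt\Delta\,J .$$
With (6.4), this gives
$$\frac{hJ'}J\ge\frac{n+2}2-C_n\sqrt\Delta-Ch^\beta .$$
Since $\Delta\ge0$, we also have $hI'/I\le n/2+n\varepsilon/4+Ch^\beta$. Subtracting,
$$h\frac d{dh}\log\frac JI\ge1-C_n(\sqrt\Delta+\varepsilon)-Ch^\beta .$$
Integrate from $h$ to $h_0$. Using (6.7), Cauchy–Schwarz, $\Theta\le\sqrt{\ell\Theta}$ and $a^2\le C_nJ/I$, we obtain
$$a(h)^2\le Ch\exp\Big(C_n\sqrt{\ell(\Theta+C)}\Big).$$
The same bound holds for the dual sections.

For $z=(x,y)\in\Sigma$ close to $z_0$ and different from it, take $h=\delta(z)$. By (4.1), $x\in S_h$ and $y\in S_h^*$. Hence
$$|x-x_0|^2+|y-y_0|^2\le Ch\exp\Big(C_n\sqrt{\ell(\Theta+C)}\Big),\qquad h\le C|x-x_0||y-y_0|.\tag{6.8}$$

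**End of the proof of Theorem 1.** It remains to obtain the exponent $1-C_n\sqrt{\rho-1}$. Enlarging $C_n$, we may assume that $\rho-1$ is below any fixed dimensional threshold. Since $\Theta\le(\rho-1)\ell$,
$$\sqrt{\ell(\Theta+C)}\le\sqrt{\rho-1}\,\ell+C/\sqrt{\rho-1}.$$
With $\zeta=C_n\sqrt{\rho-1}<1/2$, (6.8) becomes
$$|x-x_0|^2+|y-y_0|^2\le C\big(|x-x_0||y-y_0|\big)^{1-\zeta}.$$
This gives (1.1) for nearby points, with exponent $(1-\zeta)/(1+\zeta)\ge1-2\zeta$. Separated points are covered by (4.6) and boundedness. ∎

**Proof of Theorem 2.** If the densities are continuous, shrink $\Omega$ around $E$ so that $f$ is uniformly continuous on it. Then $\rho(r)\to1$ as $r\to0$, and Theorem 1 gives every exponent below $1$.

Under the Dini condition, $\Theta$ is bounded independently of $h$. By (4.5), $\ell\le C\log(1/|x-x_0|)$. Dividing (6.8) by $|x-x_0||y-y_0|$ gives the stated bound for nearby points. Separated points are treated as before. ∎

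## 7. Proof of Theorem 3

The example combines Pogorelov's singular profile with a two-piece construction in the style of Wang [W]. First let $n=3$. Write $y=(y',t)\in\mathbb R^2\times\mathbb R$ and $r=|y'|$. For a large integer $m$, put
$$k=\frac{3m-2}4,\qquad l=\frac m2-1,\qquad A=\frac{2m-1}{m-2}.$$
Set $v(0)=0$ and, elsewhere,
$$v=\begin{cases}|t|^m+Ar^2|t|^{-l},&r\le|t|^k,\\[2pt](A+\frac34)r^{m/k}+\frac14t^2r^{(m-2)/k},&r\ge|t|^k.\end{cases}$$
Then $v(s^ky',st)=s^mv(y',t)$ for $s>0$.

At $r=t=1$, both formulas give $v=1+A$, $v_t=1/2$ and $v_r=2A$. By homogeneity and symmetry, $v\in C^1(\mathbb R^3)$. Since $3m=2(2k+1)$, the determinant
$$\det D^2v=\frac{v_r}r\big(v_{rr}v_{tt}-v_{rt}^2\big)$$
is invariant under the scaling. It therefore suffices to compute it on two faces.

On $\{|t|=1,\ r\le1\}$, as $m\to\infty$,
$$\det D^2v=4A^2\big[m(m-1)-Al(l-1)r^2\big]=16m^2\big(1-r^2/2+o(1)\big).$$
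On $\{r=1,\ |t|\le1\}$, the second formula and its derivatives converge to those of $(11+t^2)r^{4/3}/4$. So, uniformly,
$$\det D^2v\to\frac{(11+t^2)(11-7t^2)}{54}\ge\frac89 .$$
On both faces, $v_r/r$ and $v_{rr}$ are positive.

Hence, for large $m$, the Hessian of each piece is locally uniformly positive definite away from the origin, and
$$\tfrac12\le\det D^2v\le17m^2\qquad\text{a.e.}$$
It follows that $v$ is strictly convex. It is also superlinear. So $Dv$ is a homeomorphism of $\mathbb R^3$, locally bi-Lipschitz away from the origin. For $n>3$, add $\frac12\sum_{i>3}y_i^2$ to $v$.

Let $Y$ be the closed unit ball with uniform density, and let $X$ be a closed ball containing $Dv(Y)$. Put $\Omega=Dv(\operatorname{int}Y)$ and $T=(Dv)^{-1}$, and define
$$f=\frac{\mathbf 1_\Omega}{|Y|\,(\det D^2v)\circ T}.$$
The map $T$ pushes $\mu$ to $\nu$ and is the gradient of the Legendre transform of $v$. It is therefore optimal for $c=-x\cdot y$. Conditions (H1)–(H4) hold, and $\rho(\cdot)\le34m^2$.

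On the third coordinate axis, $T(se_3)=(s/m)^{1/(m-1)}e_3$ for $s\ge0$. Thus $T$ has no Hölder exponent greater than $1/(m-1)$ at $0\in\Omega$. Taking $m=\lfloor\sqrt{\rho/34}\rfloor$ completes the proof. ∎
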